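\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathbf g}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\hy}{\hat y}
\newcommand{\Scat}{\operatorname{Scat}}

\title{Explicit equations for the walls of cluster scattering diagrams}
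\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The functions on the walls of a cluster scattering diagram are defined implicitly, and even in rank $2$ they have been known in closed form only for special slopes.
We give an explicit finite system of polynomial equations for the function on every ray of every rank-$2$ cluster scattering diagram.
The function is algebraic and is a quotient of two explicit binomial sums.
The affine formulas of Reineke and Reading are small cases, and two open conjectures of Elgin, Reading and Stella follow.
The equations come from a description of the scattering diagram that holds for every acyclic exchange matrix.
In higher rank, we prove algebraicity at rational points whenever there is a reddening sequence, and we show that it fails for general exchange matrices.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
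\tableofcontents

\section{Introduction}
In this paper, we compute the function attached to an arbitrary wall of an arbitrary cluster scattering diagram of rank~$2$.
Cluster scattering diagrams are constructed in \cite{GHKK} by an order-by-order procedure.
Reading \cite[Theorem~3.4]{Reading} found the function on the limiting wall in the two affine cases, as a limit of ratios of $F$-polynomials.
That method stops at affine type, because in wild type one must cross a whole cone of unknown walls to reach a given one.
We keep Reading's idea of transporting cluster variables along paths.
We transport them to the wall itself, and we use nothing about the walls crossed on the way except which side they lie on.

The answer is given in Section~\ref{rk2 sec}.
Let $B=\begin{bsmallmatrix}0&c\\-b&0\end{bsmallmatrix}$ with $b,c>0$, and let $p$ and $q$ be coprime positive integers.
Theorem~\ref{main} says that the function on the ray normal to $p\alpha_1+q\alpha_2$ is $h^{\gcd(bp,cq)}$, where $h$ comes from a distinguished power series solution of the $p+q+1$ equations
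\begin{equation}\label{bethe}
\begin{aligned}
u_i^p&=-\hy_2\,h^{bcp}\prod_{j=1}^q(1-u_iv_j)^c&&(1\le i\le p),\\
v_j^q&=-\hy_1\prod_{i=1}^p(1-u_iv_j)^b&&(1\le j\le q),\\
1&=h^{pq}\prod_{i=1}^p\prod_{j=1}^q(1-u_iv_j).
\end{aligned}
\end{equation}
In particular, the function is algebraic.
Corollary~\ref{closed} solves the equations in closed form.

In wild type, a closed formula for the function was known for $p=q=1$, by work of Reineke \cite{Reineke} and of Reineke and Weist \cite{RW}, and hence on the Weyl group orbit of that ray.
For other slopes, the same papers give a functional equation whose input is an infinite sequence of Euler characteristics of quiver moduli.
Burcroff, Lee and Mou \cite{BLM} express each coefficient as a count of tight gradings on a Dyck path, and Okada \cite{Okada} recently used such counts to establish the existence of growth rates.

Whether the functions are algebraic for all slopes is a question of Kontsevich, recorded by Gross and Pandharipande \cite{GP}.
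An affirmative answer has been announced by Kontsevich and Soibelman.
Their argument is described in \cite[Section~1.1]{Mainiero} as indirect and as producing no equations, and in \cite[Section~1.1]{KS} the subject is deferred to a separate paper.
We know of no published proof.
Mainiero \cite{Mainiero} used spectral networks to conjecture an equation in the case $b=c=3$, $(p,q)=(3,2)$.
The main point of Theorem~\ref{main} is thus that it supplies the equations, uniformly in $b$, $c$, $p$ and $q$.

The equations can be put to work.
Of the eighteen conjectures of Elgin, Reading and Stella \cite{ERS} on rank-$2$ coefficients, three were left open by \cite{Akagi,BLMMR}.
We prove two of them: an exact formula in a wild case (Theorem~\ref{ERS13}) and a bound on denominators (Theorem~\ref{ERS4}).
We do not address the third, which concerns log-concavity.

The source of \eqref{bethe} is Theorem~\ref{acyclic} in Section~\ref{acyclic sec}.
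It determines the function at every point of the cluster scattering diagram of every acyclic exchange matrix, from $n$ equations modeled on exchange relations.
The combinatorial constructions of \cite{Reading} and \cite{RS} cover acyclic finite and affine type.
As an application, Corollary~\ref{roots} shows that the walls are normal to roots in the skew-symmetrizable acyclic case, as expected in \cite[Section~2.3]{Reading}.

In Section~\ref{alg sec}, we ask whether algebraicity needs any hypothesis on $B$.
Theorem~\ref{red} proves algebraicity of the wall-crossing at every rational point, in any rank, when $B$ has a reddening sequence.
Theorem~\ref{counter} gives a $4\times4$ exchange matrix for which the conclusion is false.

\section{Transposed cluster scattering diagrams and their factorizations}
We use the transposed, principal-coefficients conventions of \cite[Section~2]{Reading}, which we now recall.

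\subsection{Walls and path-ordered products}
Let $B=[b_{ij}]$ be an $n\times n$ integer matrix with $\delta_ib_{ij}=-\delta_jb_{ji}$, where the $\delta_i^{-1}$ are positive integers with no common factor.
Let $V$ be a real vector space with a basis of \newword{simple roots} $\alpha_1,\ldots,\alpha_n$, spanning a lattice $Q$.
Let $Q^+$ be the set of nonzero vectors in $Q$ with nonnegative coordinates.
The \newword{simple co-roots} are $\alpha_i^\vee=\delta_i^{-1}\alpha_i$, and $\rho_1,\ldots,\rho_n\in V^*$ is the basis dual to them.
The $\rho_i$ span the \newword{dominant chamber} $D$.
For primitive $\beta\in Q^+$, write $\beta^\vee$ for the primitive vector of the co-root lattice on the same ray.
Define a bilinear form by $\omega(\alpha_i^\vee,\alpha_j)=b_{ij}$.
\newword{Roots} are the real and imaginary roots for the Cartan matrix with off-diagonal entries $a_{ij}=-|b_{ij}|$.

Put $\hy_j=y_j\prod_ix_i^{b_{ij}}$, and let $\m$ be the maximal ideal of $\QQ[[\hy]]=\QQ[[\hy_1,\ldots,\hy_n]]$.
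Monomials $x^\lambda$ and $\hy^\beta$ are formed using coordinates in the bases $\rho_i$ and $\alpha_i$ respectively.
A \newword{wall} is a closed convex cone of codimension $1$ in $V^*$, contained in $\beta^\perp$ for a primitive $\beta\in Q^+$, together with a power series $f$ in $\hy^\beta$ with constant term~$1$.
It is \newword{outgoing} if it does not contain $\omega(\,\cdot\,,\beta)$.
Crossing the wall fixes the $y_j$ and acts by
\[x^\lambda\mapsto x^\lambda f^{\pm\br{\lambda,\beta^\vee}},\]
with the sign $+$ when $\br{\,\cdot\,,\beta}$ is decreasing.
A \newword{path-ordered product} is the composition of these automorphisms along a generic path, with the first wall crossed acting first.
Modulo any power of $\m$, only finitely many walls are involved.

The cluster scattering diagram $\Scat^T(B)$ consists of the walls $(\alpha_i^\perp,1+\hy_i)$ and of outgoing walls, chosen so that path-ordered products depend only on endpoints.
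It exists and is unique up to equivalence \cite[Theorem~1.12]{GHKK}, and we take it to have minimal support.
Call $\theta\in\beta^\perp$ \newword{general} if the only vectors of $Q$ orthogonal to $\theta$ are the multiples of $\beta$.
For such $\theta$, write $f_\theta$ for the product of the functions on all walls containing $\theta$.
These functions determine the diagram up to equivalence.

The following is \cite[Corollary~2.6 and Theorem~2.8]{Reading}, which rest on \cite{GHKK}.

\begin{theorem}\label{gfan}
No wall meets the interior of a maximal cone of the $\g$-vector fan of $B$.
If two maximal cones share a facet with primitive normal $\beta\in Q^+$, then the function at general points of that facet is $1+\hy^\beta$.
\end{theorem}

\subsection{Factoring at a point}
Fix any $\theta\in V^*$.
Call $\beta$, or $\hy^\beta$, \newword{positive}, \newword{neutral} or \newword{negative} according to the sign of $\br{\theta,\beta}$.
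Accordingly $\m=\m_+\oplus\m_0\oplus\m_-$, and we put $\m_{\le0}=\m_0\oplus\m_-$.
By splitting its logarithm, each $E\in1+\m$ factors uniquely as
\begin{equation}\label{WH}
E=E_+E_{\le0}\qquad\text{with }E_+\in1+\m_+\text{ and }E_{\le0}\in1+\m_{\le0}.
\end{equation}

Let $\G$ be the group of continuous automorphisms $\q$ of $\QQ[x^{\pm1}][[\hy]]$ that fix the $y_j$ and have $\q(x_i)/x_i\in1+\m$ for all $i$.
Replacing $\m$ by $\m_+$, $\m_0$, $\m_-$ or $\m_{\le0}$ defines subgroups $\G_+$, $\G_0$, $\G_-$ and $\G_{\le0}$.
Let $\p\in\G$ be the path-ordered product from the interior of $D$ to the interior of $-D$.
The next proposition is standard and is due to Kontsevich and Soibelman (see \cite[Section~1.2]{GHKK}).
We include the proof to fix the order of the factors.

\begin{proposition}\label{factor}
There is a unique factorization $\p=\p_+\p_0\p_-$ with $\p_+\in\G_+$, $\p_0\in\G_0$ and $\p_-\in\G_-$.
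Modulo any power of $\m$, the factor $\p_0$ is the path-ordered product along a short segment near $\theta$, with direction in the interior of $-D$, that crosses the hyperplane of every wall containing $\theta$.
\end{proposition}
\begin{proof}
Uniqueness holds because $\G_+\cap\G_{\le0}$ and $\G_0\cap\G_-$ are trivial.
The same is true modulo each power of $\m$, so we may assume that there are finitely many walls.
Take $\nu$ in the interior of $D$ and follow the line $\theta+t\nu$, slightly perturbed, as $t$ decreases from $+\infty$ to $-\infty$.
The line meets $\beta^\perp$ at $t=-\br{\theta,\beta}/\br{\nu,\beta}$.
It therefore crosses first walls with negative normal, then walls with neutral normal near $\theta$, and finally walls with positive normal.
\end{proof}

For $j=1,\ldots,n$, define
\begin{equation}\label{FGH}
F_j=\frac{x_j}{\p_+^{-1}(x_j)},\qquad G_j=\frac{\p_0\p_-(x_j)}{x_j},\qquad H_j=\frac{\p_0(x_j)}{x_j}.
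\end{equation}
Then $F_j\in1+\m_+$ and $G_j\in H_j\cdot(1+\m_-)$, so $H_j$ is the sum of the neutral terms of $G_j$.
If $\theta$ is a general point of $\beta^\perp$, then Proposition~\ref{factor} says that
\begin{equation}\label{H f}
H_j=f_\theta^{\br{\rho_j,\beta^\vee}}.
\end{equation}

\section{Scattering diagrams of acyclic type}\label{acyclic sec}
In this section $B$ is \newword{acyclic}, and we index it so that $b_{ij}\ge0$ whenever $i<j$.

\subsection{The exchange equations}

\begin{theorem}\label{acyclic}
For every $\theta\in V^*$, the series in \eqref{FGH} form the unique solution, with $F_j\in1+\m_+$ and $G_j\in1+\m_{\le0}$, of the equations
\begin{equation}\label{exch}
F_jG_j=1+\hy_j\prod_{i<j}G_i^{\,b_{ij}}\prod_{i>j}F_i^{-b_{ij}}\qquad(j=1,\ldots,n).
\end{equation}
If $\theta$ is a general point of $\beta^\perp$, then $f_\theta^{\br{\rho_j,\beta^\vee}}$ is the sum of the neutral terms of~$G_j$.
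\end{theorem}
\begin{proof}
Knowing the $F_i$ and $G_i$ modulo $\m^k$ determines the right sides of \eqref{exch} modulo $\m^{k+1}$.
By \eqref{WH}, it then determines the $F_j$ and $G_j$ modulo $\m^{k+1}$.
This proves uniqueness.

Mutate the initial seed at $n,n-1,\ldots,1$ in that order.
The exchange relations are
\begin{equation}\label{relations}
x_jx_j'=1+y_j\prod_{i<j}x_i^{b_{ij}}\prod_{i>j}(x_i')^{-b_{ij}},
\end{equation}
so $x_j'$ has $\g$-vector $-\rho_j$.
By Theorem~\ref{gfan}, we have $\p=\s_1\s_2\cdots\s_n$, where $\s_j$ sends $x_j$ to $x_j(1+\hy_j)$ and fixes the other $x_i$.

Put $\q_j=\p_+^{-1}\s_1\cdots\s_j$, so that $\q_0=\p_+^{-1}$ and $\q_n=\p_0\p_-$.
Since $\s_j$ moves only $x_j$,
\[\q_j(x_i)=\begin{cases}\q_n(x_i)=x_iG_i&\text{if }i\le j,\\ \q_0(x_i)=x_i/F_i&\text{if }i>j.\end{cases}\]
Substituting these values into $\q_j(x_j)=\q_{j-1}(x_j)\bigl(1+\q_{j-1}(\hy_j)\bigr)$ gives \eqref{exch}.
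The last assertion is \eqref{H f}.
\end{proof}

The uniqueness argument uses only the splitting \eqref{WH}.
It remains valid if we extend scalars, adjoin roots of the $\hy_i$, or identify variables $\hy_i$ that have the same value of $\br{\theta,\alpha_i}$.

\begin{remark}
Equations \eqref{exch} are the relations \eqref{relations} with $x_jG_j$ in place of $x_j$ and $x_j^{-1}F_j$ in place of $x'_j$.
They give a recursion in which no equations have to be solved, as requested in \cite[Section~3]{ERS}.
To obtain the terms of degree $k$, subtract $(F_j-1)(G_j-1)$ from the right side of \eqref{exch}, and assign each term of degree $k$ to $F_j$ if it is positive and to $G_j$ if not.

The splitting \eqref{WH} is a formal Wiener--Hopf factorization.
Wall-crossing has been treated as a Riemann--Hilbert problem before, notably in the integral equations of Gaiotto, Moore and Neitzke \cite{GMN}.
\end{remark}

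\subsection{Walls and roots}
When $B$ is skew-symmetric and acyclic, every wall is normal to a root.
This result of \cite{GHKK} is quoted as \cite[Theorem~2.3]{Reading}.
We remove the first hypothesis by folding.
Folding of scattering diagrams is studied in \cite{MQ,Zhou}, but the case we need can be read off from \eqref{exch}.

\begin{corollary}\label{roots}
Suppose $B$ is acyclic and $\beta\in Q^+$ is primitive.
If $f_\theta\neq1$ for some general $\theta\in\beta^\perp$, then $\beta$ is a root.
\end{corollary}
\begin{proof}
Take disjoint sets $I_1,\ldots,I_n$ with $|I_i|=\delta_i^{-1}$, so that $|I_j|b_{ij}=-|I_i|b_{ji}$.
For $i<j$, choose a nonnegative integer matrix indexed by $I_i\times I_j$ with all column sums $b_{ij}$ and all row sums $-b_{ji}$.
These blocks, together with zero diagonal blocks, define an acyclic skew-symmetric matrix $\tilde B$.
Let $\pi$ be the linear map with $\pi(\alpha_k)=\alpha_i$ for $k\in I_i$.

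Consider \eqref{exch} for $\tilde B$ at the point $\theta\circ\pi$, and set $\hy_k=\hy_i$ for $k\in I_i$.
The specialized equations are solved by $F_k=F_i$ and $G_k=G_i$.
By uniqueness, $H_k$ specializes to $H_i$.
Some $H_i$ is not $1$, so $\Scat^T(\tilde B)$ has a wall whose normal $\tilde\beta$ is neutral.
Then $\tilde\beta$ is a positive root, and $\pi(\tilde\beta)$ is a multiple of $\beta$.

We claim that $\pi$ sends every positive root $\tilde\beta$ to a root, and argue by induction on height.
Let $s_i$ be the simple reflection $\alpha_j\mapsto\alpha_j-a_{ij}\alpha_i$, and let $\tilde s_i$ be the product of the commuting simple reflections indexed by $I_i$.
Then $\pi\tilde s_i=s_i\pi$.
The vector $\pi(\tilde\beta)$ has connected support, so if no $s_i$ lowers its height, it is an imaginary root \cite[Theorem~5.4]{Kac}.
Suppose $s_i$ lowers its height.
Either $\tilde\beta$ is simple and the claim is clear, or $\tilde s_i\tilde\beta$ is a positive root of smaller height and induction applies.

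Finally, real roots are primitive, and a nonzero lattice vector that is a rational multiple of an imaginary root is a root \cite[Proposition~5.5]{Kac}.
\end{proof}

\section{Scattering diagrams of rank $2$}\label{rk2 sec}
Now let $B=\begin{bsmallmatrix}0&c\\-b&0\end{bsmallmatrix}$ with $b,c>0$.
Apart from the two coordinate lines, the walls are rays in the second quadrant.
Fix coprime positive integers $p$ and $q$, and put
\[\beta=p\alpha_1+q\alpha_2,\qquad z=\hy_1^p\hy_2^q,\qquad g=\gcd(bp,cq).\]
Then $\beta^\vee=(bp\,\alpha_1^\vee+cq\,\alpha_2^\vee)/g$.
The ray normal to $\beta$ is spanned by the general point $\theta$ with $\br{\theta,\alpha_1}=-q$ and $\br{\theta,\alpha_2}=p$.
Write
\[f_{p,q}=f_\theta=1+\sum_{k\ge1}\tau^{b,c}(kp,kq)\,z^k.\]
These are the coefficients studied in \cite{ERS,BLMMR}, with $b$ and $c$ labeled so that $\tau^{b,c}(1,q)=\frac gb\binom bq$.

\subsection{The function on an arbitrary wall}
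Let $\mathcal O=\CC[[\hy_1^{1/q},\hy_2^{1/p}]]$, with maximal ideal $\n$.
Let $\epsilon_1,\ldots,\epsilon_p\in\mathcal O$ be the $p$-th roots of $-\hy_2$, and let $\eta_1,\ldots,\eta_q\in\mathcal O$ be the $q$-th roots of $-\hy_1$.

\begin{theorem}\label{main}
The system \eqref{bethe} has a unique solution with $u_i\in\epsilon_i(1+\n)$, $v_j\in\eta_j(1+\n)$ and $h\in1+\n$.
For this solution,
\[f_{p,q}=h^g=\prod_{i=1}^p\prod_{j=1}^q(1-u_iv_j)^{-g/(pq)}.\]
In particular, $f_{p,q}$ is algebraic over $\QQ(z)$.
\end{theorem}
\begin{proof}
Rewrite \eqref{bethe} in the unknowns $u_i/\epsilon_i$, $v_j/\eta_j$ and $h$, canceling the factors $-\hy_2$ and $-\hy_1$.
This is a polynomial system over $\CC[\hy_1^{1/q},\hy_2^{1/p}]$.
Modulo $\n$, it is solved by setting all unknowns equal to $1$, and the Jacobian matrix there is triangular with diagonal entries $p$, $q$ and $pq$.
By the implicit function theorem, there is a unique solution of the stated form, and it is algebraic.

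We build a solution of \eqref{exch} from it.
To keep track of signs, substitute $\hy_1w^{-q}$ for $\hy_1$ and $\hy_2w^p$ for $\hy_2$, so that the exponent of $w$ in each monomial is its pairing with $\theta$.
Writing $u=w^{-1}$, the equations \eqref{exch} become
\begin{equation}\label{exch2}
F_1G_1=1+\hy_1u^qF_2^b,\qquad F_2G_2=1+\hy_2w^pG_1^c.
\end{equation}
Here $F_1-1$ and $F_2-1$ must involve only positive powers of $w$, while $G_1$ and $G_2$ must involve only nonpositive powers.
All four must be $1$ modulo $\n$.
Define
\begin{equation}\label{polys}
F_2=\prod_{i=1}^p(1-u_iw),\qquad G_1=h^{bp}\prod_{j=1}^q(1-v_ju).
\end{equation}

The second line of \eqref{bethe} says that the polynomial $w^q+\hy_1F_2^b$ vanishes at the distinct points $w=v_j$.
Thus it equals $P(w)\prod_j(w-v_j)$ for some $P\in\mathcal O[w]$, and $P\equiv1$ modulo $\n$.
Since $\prod_j(-\eta_j)=\hy_1$, comparing constant terms gives $P(0)=\prod_j(\eta_j/v_j)$.
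By \eqref{bethe},
\[P(0)^q=\prod_{i,j}(1-u_iv_j)^{-b}=h^{bpq},\]
so $P(0)=h^{bp}$.
Therefore $F_1=h^{-bp}P$ has constant term $1$ and satisfies the first equation of \eqref{exch2}.

The first line of \eqref{bethe} says that the polynomial $u^p+\hy_2G_1^c$ vanishes at the distinct points $u=u_i$.
Thus it equals $G_2\prod_i(u-u_i)$ for some $G_2\in\mathcal O[u]$, and $G_2\equiv1$ modulo $\n$.
Multiplying by $w^p$ gives the second equation of \eqref{exch2}.

By the uniqueness in Theorem~\ref{acyclic}, these polynomials are the series \eqref{FGH}.
The neutral part of $G_1$ is $h^{bp}$, and by \eqref{H f} it is also $f_{p,q}^{bp/g}$.
Hence $f_{p,q}=h^g$.
This series lies in $\QQ[[z]]$ and is algebraic over $\CC(\hy_1,\hy_2)$, so it is algebraic over $\QQ(z)$.
\end{proof}

\begin{remark}
The question in \cite{GP} concerns the diagram with initial functions $(1+x)^c$ and $(1+y)^b$.
By a change of lattice \cite[Section~2]{BLMMR}, its function in direction $(p,q)$ is $f_{p,q}^{bc/g}=h^{bc}$, evaluated at $z=x^py^q$.
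Thus Theorem~\ref{main} also gives equations for those functions.
The passage from a Wiener--Hopf factor to the small roots of a polynomial is familiar from the kernel method for lattice paths \cite{BF}.
Here there are two kernels, each built from the small roots of the other.
\end{remark}

We now solve the equations.
For a $p\times q$ matrix $K=[k_{ij}]$ of nonnegative integers, write $r_i$ for its row sums, $s_j$ for its column sums and $|K|$ for the sum of its entries.
Summing over all such matrices, define
\[Z_\sigma=\sum_K\,\prod_{i=1}^p\prod_{j=1}^q(-\epsilon_i\eta_j)^{k_{ij}}\binom{\bigl(cq\,r_i+bp\,s_j-bc|K|-\sigma\bigr)/(pq)}{k_{ij}}.\]
The elements $-\epsilon_i\eta_j$ are the $pq$-th roots of $-z$.

\begin{corollary}\label{closed}
For all $b,c>0$ and all coprime $p,q>0$, we have $f_{p,q}=Z_g/Z_0$.
\end{corollary}
\begin{proof}
Put $t_{ij}=u_iv_j$ and $R=\prod_{i,j}(1-t_{ij})$.
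Extracting roots in \eqref{bethe} gives $t_{ij}=\epsilon_i\eta_j\phi_{ij}(t)$, where
\[\phi_{ij}(t)=R^{-bc/(pq)}\prod_{j'}(1-t_{ij'})^{c/p}\prod_{i'}(1-t_{i'j})^{b/q}.\]
The Lagrange--Good formula (see \cite{Gessel}) states that if $t_a=e_a\phi_a(t)$ for each index $a$, then for any power series $\Psi$,
\[\sum_Ke^K\,[t^K]\Bigl(\Psi\prod_a\phi_a^{k_a}\Bigr)=\frac{\Psi(t)}{\det\bigl(I-[e_a\,\partial\phi_a/\partial t_{a'}]\bigr)}.\]
For $\Psi=R^{-\sigma/(pq)}$, the expression in parentheses on the left is a product of powers of the $1-t_{ij}$, and the binomial theorem identifies the left side with $Z_\sigma$.
The determinant does not depend on $\sigma$, so $Z_g/Z_0=R^{-g/(pq)}=f_{p,q}$.
\end{proof}

Transposing $K$ exhibits the symmetry $\tau^{b,c}(i,j)=\tau^{c,b}(j,i)$, which we use below.

\subsection{Some small slopes}

\begin{example}
For $p=q=1$, put $t=u_1v_1$.
Then \eqref{bethe} gives $h=(1-t)^{-1}$ and $t=zh^{bc-b-c}$, so
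\[h=1+zh^{(b-1)(c-1)}.\]
This is the formula of \cite{Reineke,RW}.
For $b=c=2$ it gives $f_{1,1}=(1-z)^{-2}$, which is the first half of \cite[Theorem~3.4]{Reading}.
\end{example}

Next take $(p,q)=(2,1)$.
Let $a_i\in1+\n$ be the square root of $1-u_iv_1$, and put $e=h(a_1^2+a_2^2)$.
By \eqref{bethe}, we have $a_1a_2=h^{-1}$ and $v_1=-\hy_1h^{-2b}$.
Moreover $1-a_1^2=\kappa a_1^c$ and $1-a_2^2=-\kappa a_2^c$, where $\kappa^2=-zh^{2b(c-2)}$.
Eliminating $\kappa$ from these two equations, and also multiplying them, we obtain
\begin{equation}\label{slope2}
a_1^c+a_2^c=h^{-2}(a_1^{c-2}+a_2^{c-2}),\qquad 1-eh^{-1}+h^{-2}=zh^{2b(c-2)-c}.
\end{equation}

\begin{example}
For $b=1$ and $c=4$, the first equation of \eqref{slope2} gives $h=e/(e^2-2)$.
The second then gives $e^2=4/(1+z)$.
Since $g=2$, we find $f_{2,1}=(1+z)/(1-z)^2$.
Up to swapping the indices, this is the second half of \cite[Theorem~3.4]{Reading}.
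\end{example}

The next value of $c$ is wild.
The following theorem is \cite[Conjecture~13]{ERS}.

\begin{theorem}\label{ERS13}
For $j\ge1$,
\[\tau^{1,5}(2j,j)=\frac1j\sum_{\ell\ge0}\binom{\ell}{j-\ell+1}\binom{j+\ell-1}{\ell}.\]
\end{theorem}
\begin{proof}
Here $g=1$.
Dividing the first equation of \eqref{slope2} by the unit $a_1+a_2$ gives $h=(e-1)/(e^2-e-1)$.
The second equation is $z=h^{-1}(1-eh^{-1}+h^{-2})$.
Since $e\equiv2$ modulo $\n$, we can write $e=(2+t)/(1+t)$ with $t\in\n$.
The two equations become
\[h=\frac{1+t}{1-t-t^2},\qquad z=t(1-t-t^2).\]
Thus $f_{2,1}=h=z^{-1}-t^{-1}$.
By Lagrange inversion, the coefficient of $z^j$ in $-t^{-1}$ is $\frac1j[t^{j+1}](1-t-t^2)^{-j}$.
Expanding in powers of $t(1+t)$ gives the stated sum.
\end{proof}

\subsection{Denominators}
For $i,j>0$, the coefficient $\tau^{b,c}(i,j)$ is a polynomial in $b$, $c$ and $g$ with rational coefficients \cite{Akagi,BLMMR}.
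The following theorem is \cite[Conjecture~4]{ERS}.

\begin{theorem}\label{ERS4}
For $i,j>0$, the polynomial $\max(i,j)!\,\tau^{b,c}(i,j)$ lies in $\ZZ[b,c,g]$.
\end{theorem}

The proof uses Hurwitz series.
Regarding $b$ and $c$ as indeterminates, let $\mathcal H$ be the ring of series $\sum_{i,j\ge0}m_{ij}\,\hy_1^i\hy_2^j/j!$ with $m_{ij}\in\ZZ[b,c]$.
Let $\I$ be the ideal of those series that vanish at $\hy_2=0$.

\begin{lemma}\label{hurwitz}
Let $\mathcal A$ be a commutative $\mathcal H$-algebra that is free of finite rank, and let $\varphi\in\I\mathcal A$.
Then $\varphi^k/k!\in\I\mathcal A$ for $k\ge1$.
Consequently $\log(1+\varphi)\in\I\mathcal A$, and $(1+\varphi)^b$ and $(1+\varphi)^c$ lie in $1+\I\mathcal A$.
\end{lemma}
\begin{proof}
For $\mathcal A=\mathcal H$, use induction on $k$.
The derivative of $\varphi^k/k!$ with respect to $\hy_2$ is $\varphi'\varphi^{k-1}/(k-1)!\in\mathcal H$, and integration from $0$ maps $\mathcal H$ into $\I$.
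The general case follows by expanding $\varphi$ in a basis and applying the multinomial theorem.
The series for $\log(1+\varphi)$, $(1+\varphi)^b$ and $(1+\varphi)^c$ are $\ZZ[b,c]$-combinations of the $\varphi^k/k!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ERS4}]
Write $(i,j)=(kp,kq)$.
By symmetry, we may assume that $p\le q$.
We continue the notation of the proof of Theorem~\ref{main}.

Let $A(u)$ be the remainder of $G_1^c$ modulo $\prod_i(u-u_i)$, and let $C(w)$ be the remainder of $F_2^b$ modulo $\prod_j(w-v_j)$.
The polynomial $u^p+\hy_2A$ is monic of degree $p$ and divisible by $\prod_i(u-u_i)$, so the two are equal.
Likewise $w^q+\hy_1C=\prod_j(w-v_j)$.
Therefore
\begin{equation}\label{AC}
F_2=1+\hy_2w^pA(w^{-1}),\qquad G_1=\frac{1+\hy_1u^qC(u^{-1})}{C(0)}.
\end{equation}
Taking the constant terms of $G_1$ and $G_2$ and using \eqref{H f}, we also find
\begin{equation}\label{H12}
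h^{bp}=H_1=C(0)^{-1},\qquad h^{cq}=H_2=C(0)^{-c}A(0)^{-1}.
\end{equation}

We can compute $A$ and $C$ by iteration, starting from $A=C=1$ and always defining $F_2$ and $G_1$ by \eqref{AC}.
First replace $C$ by the remainder of $F_2^b$ modulo $w^q+\hy_1C$.
Then replace $A$ by the remainder of $G_1^c$ modulo $u^p+\hy_2A$.
If two pairs $(A,C)$ agree modulo $\m^r$, then after one round they agree modulo $\m^{r+1}$.
Thus the iteration converges to the true pair.

Now run the iteration with $b$ and $c$ indeterminate.
We claim that $A-1$ and $C-1$ always have coefficients in $\I$.
If they do at some stage, then $F_2\in1+\I[w]$.
Lemma~\ref{hurwitz}, applied to $\mathcal H[w]/(w^q+\hy_1C)$, proves the claim for the new $C$.
Next, $G_1\in1+\hy_1u^q+\I[u]$.
In $\mathcal A=\mathcal H[u]/(u^p+\hy_2A)$ we have $u^q=-\hy_2u^{q-p}A\in\I\mathcal A$, because $q\ge p$.
Thus the image of $G_1$ lies in $1+\I\mathcal A$, and Lemma~\ref{hurwitz} proves the claim for the new $A$.

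Passing to the limit and using \eqref{H12}, we obtain elements $L_1,L_2\in\I$ that specialize to $bp\log h$ and $cq\log h$ for all positive integers $b$ and $c$.
In particular $cqL_1=bpL_2$.
Since $bp$ and $cq$ are coprime in the unique factorization domain $\ZZ[b,c]$, the series $L=L_1/(bp)$ lies in $\I$.
Finally, $f_{p,q}=\sum_{r\ge0}g^rL^r/r!$, and each $L^r/r!$ lies in $\mathcal H$.
Hence $j!\,\tau^{b,c}(i,j)\in\ZZ[b,c,g]$.
\end{proof}

\section{Algebraicity in higher rank}\label{alg sec}
In rank $2$, the algebraicity in Theorem~\ref{main} concerns the automorphism $\p_0$ at a rational point $\theta$.
In that form the statement makes sense for any exchange matrix.
When $n>2$, a rational point can lie on infinitely many walls, and the series $H_j$ describe the effect of crossing all of them.
We make no claim about algebraicity of the individual wall functions in that case.

\subsection{Reddening sequences}
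The matrix $B$ has a \newword{reddening sequence} if $-D$ is a cone of its $\g$-vector fan.
As we saw in the proof of Theorem~\ref{acyclic}, this holds for every acyclic $B$.

\begin{theorem}\label{red}
If $B$ has a reddening sequence and $\theta$ is rational, then $H_1,\ldots,H_n$ are algebraic over $\QQ(\hy_1,\ldots,\hy_n)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{gfan}, $\p$ is a finite composition of wall-crossings with binomial functions.
Thus $\p(x_j)=x_jE_j(\hy)$ and $\p^{-1}(x_j)=x_j/E_j'(\hy)$, where $E_j$ and $E_j'$ are quotients of polynomials with constant term $1$.
Applying the identities $\p_+^{-1}\p=\p_0\p_-$ and $\p_+^{-1}=\p_0\p_-\p^{-1}$ to $x_j$ gives
\begin{equation}\label{two sides}
F_jG_j=E_j(Y)=E_j'(Y'),
\end{equation}
where $Y_k=\hy_k\prod_iF_i^{-b_{ik}}$ and $Y'_k=\hy_k\prod_iG_i^{\,b_{ik}}$.

Scale $\theta$ so that the $\br{\theta,\alpha_i}$ are integers, and substitute $\hy_iw^{\br{\theta,\alpha_i}}$ for $\hy_i$.
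We now work in $\Lambda=\QQ[w^{\pm1}][[\hy]]$.
If $P$ is a polynomial with constant term $1$, then the exponents of $w$ in $P(Y)$ are bounded below.
The same is then true of $P(Y)_{\le0}=P(Y)/P(Y)_+$, which is therefore a polynomial in $w^{-1}$ over $\QQ[[\hy]]$.
By \eqref{two sides}, $G_j=E_j(Y)_{\le0}$ is a quotient of two such polynomials.
In the same way, $F_j=E'_j(Y')_+$ is a quotient of two polynomials in $w$ with constant term $1$.
All of these polynomials are $1$ modulo~$\m$.

Let $\mathcal K$ be the field generated over $\QQ(\hy)$ by their finitely many coefficients.
It contains $H_j$, which is the value of $G_j$ at $w=\infty$.
In characteristic zero, an element of $\mathcal K$ is algebraic over $\QQ(\hy)$ if it is killed by every $\QQ(\hy)$-linear derivation $\partial$ of $\mathcal K$.
After multiplying $\partial$ by a nonzero power series, we may assume that it maps the generators into $\QQ[[\hy]]$.
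Extend it to $\mathcal K(w)$ by $\partial w=0$.

The logarithmic derivatives $\partial F_j/F_j$ and $\partial G_j/G_j$ lie in $\Lambda$.
The first involves only positive powers of $w$, and the second only nonpositive powers.
The first equality in \eqref{two sides} holds in $\mathcal K(w)$, and differentiating it gives
\[\frac{\partial F_j}{F_j}+\frac{\partial G_j}{G_j}=-\sum_{i,k}b_{ik}\,\frac{Y_kE_{j,k}(Y)}{E_j(Y)}\,\frac{\partial F_i}{F_i},\]
where $E_{j,k}$ is the $k$-th partial derivative of $E_j$.
Each $Y_k$ lies in $\m\Lambda$.
So if all the $\partial F_i/F_i$ lie in $\m^r\Lambda$, then the left side lies in $\m^{r+1}\Lambda$.
Separating the powers of $w$, so does each of its two summands.
By induction they vanish.
Thus $\partial G_j=0$, and hence $\partial H_j=0$.
\end{proof}

\subsection{A transcendental example}
The hypothesis on $B$ in Theorem~\ref{red} cannot be dropped.
Take
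\[B=\begin{bmatrix}0&2&0&-2\\-2&0&2&0\\0&-2&0&2\\2&0&-2&0\end{bmatrix},\qquad\theta=-\rho_1+\rho_2+\rho_3-\rho_4.\]

\begin{theorem}\label{counter}
For this $B$ and $\theta$, the series $H_1/H_3$ is transcendental over $\QQ(\hy_1,\ldots,\hy_4)$.
\end{theorem}

The proof uses an infinite group of symmetries fixing $\theta$, an instance of the Weyl group actions on scattering diagrams studied in \cite{Zhou}.
We obtain the symmetries directly from mutation invariance \cite[Theorem~1.24]{GHKK}.
For skew-symmetric $B$ and in our conventions, that theorem implies the following.
Suppose $\br{\theta,\alpha_k}$ is nonzero, with sign $\varepsilon$.
For $\gamma=\sum_id_i\alpha_i$, let $\gamma'$ be obtained by replacing $d_k$ with
\[-d_k+\sum_j\max(-\varepsilon b_{kj},0)\,d_j,\]
and define $\theta\mapsto\theta'$ by $\br{\theta',\gamma'}=\br{\theta,\gamma}$.
Then this linear map carries the walls of $\Scat^T(B)$ near $\theta$ to the walls of $\Scat^T(\mu_k(B))$ near $\theta'$, with each $\hy^\gamma$ in the attached functions replaced by $\hy^{\gamma'}$.

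\begin{proof}[Proof of Theorem~\ref{counter}]
A vector $\gamma=\sum_id_i\alpha_i$ is neutral if and only if $d_1-d_3=d_2-d_4$.
Call this common value $m(\gamma)$.
For neutral $\gamma$, we compute $\omega(\,\cdot\,,\gamma)=-2m(\gamma)\theta$.
This has two consequences.
First, $\omega$ vanishes on pairs of neutral vectors, so crossing a wall that contains $\theta$ fixes all neutral monomials.
Second, the walls containing $\theta$ are not initial walls, so they are outgoing, and hence their normals have $m(\gamma)>0$.

Since $\br{\rho_1-\rho_3,\gamma}=m(\gamma)$, the series $H_1/H_3$ is the product of the functions on the walls crossed near $\theta$, each raised to the power $m(\gamma)$ for its primitive normal $\gamma$.
In the variables $S=\hy_1\hy_2$, $X=\hy_1\hy_3$ and $Y=\hy_2\hy_4$, we therefore have
\[H_1/H_3=1+S\,A(X,Y)+O(S^2),\qquad A(X,Y)=\sum_{i,j\ge0}c_{ij}X^iY^j.\]
Here $c_{ij}$ is the coefficient of $\hy^\gamma$ in the function at any general point of $\gamma^\perp$ close enough to $\theta$, where $\gamma$ has coordinates $(i+1,j+1,i,j)$.
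Only the initial walls $\alpha_1^\perp$ and $\alpha_2^\perp$ contribute to $c_{00}$, and $\br{\theta,\alpha_1}<0$, so $c_{00}=\tau^{2,2}(1,1)=2$.

Mutating at $1$, then at $3$, and then swapping the indices $1$ and $3$ returns both $B$ and $\theta$ to themselves.
The same holds for the indices $2$ and $4$.
The resulting maps on normal vectors send $(d_1,d_2,d_3,d_4)$ to
\[(2d_2-d_3,\ d_2,\ 2d_2-d_1,\ d_4)\qquad\text{and}\qquad(d_1,\ 2d_1-d_4,\ d_3,\ 2d_1-d_2).\]
Thus $c_{ij}=c_{2j-i+1,\,j}=c_{i,\,2i-j+1}$, where $c_{ij}=0$ if an index is negative.
Every pair of integers is uniquely of the form $(i,j)=\bigl(r+\binom k2,\,r+\binom{k+1}2\bigr)$ with $r,k\in\ZZ$.
The two symmetries fix $r$ and send $k$ to $-1-k$ and to $1-k$, so together they act transitively on the values of $k$.
It follows that
\[A(X,Y)=\psi(XY)\sum_{k\in\ZZ}X^{\binom k2}Y^{\binom{k+1}2}\]
for a power series $\psi$ with $\psi(0)=2$.

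Suppose $H_1/H_3$ is algebraic.
Then its coefficient $A$ is algebraic over $\QQ(X,Y)$.
In particular $A$ converges near the origin, and so does $\psi$.
For all but finitely many small $t\ne0$, the function
\[X\mapsto A(X,t/X)=\psi(t)\sum_{k\in\ZZ}t^{\binom{k+1}2}X^{-k}\]
is then an algebraic function of $X$.
But it is holomorphic on $\CC\setminus\{0\}$ with an essential singularity at $0$, which is a contradiction.
\end{proof}

\end{document}
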